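\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\let\le\leqslant
\let\ge\geqslant

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corA}[theoremA]{Corollary}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\T}{\otimes}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
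\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\ta}{\widetilde{a}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\bbY}{\mathbf{Y}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\SL}{\mathsf{SL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\CT}{CT}

\begin{document}

\title{Multipliers of Demazure modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tensoring with a dominant character of a Borel subgroup $B$ preserves the class of modules filtered by Demazure modules; this is a theorem of Polo and Mathieu. For an arbitrary complex reductive group we find all $B$-modules with this property: they are the modules filtered by $\rho$-twists of van der Kallen modules.
In particular, these twists are the standard objects of a monoidal highest weight structure on $B$-modules, in every Lie type.
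Their characters, the Demazure atoms multiplied by $e^\rho$, form a basis of the group ring of the weight lattice which contains the Weyl characters and has nonnegative structure constants. The basis is also positive under plethysm and under restriction along any homomorphism of reductive groups.
As an application, we obtain a positive Cauchy expansion for every $B$-stable subspace of a representation, for instance for staircase tensors of any order.
\end{abstract}

\maketitle
{\small
\tableofcontents
}

\setcounter{section}{-1}
\section{Introduction}

Let $G$ be a complex reductive group with a Borel subgroup $B$, weight lattice $P$ and Weyl group $W$. The Weyl characters $\chi_\la$ form a basis of $\bZ[P]^W$, and
\[
\chi_\la\,\chi_\mu=\sum_\nu c_{\la,\mu}^\nu\,\chi_\nu,\qquad c_{\la,\mu}^\nu\ge 0 .
\]
The same basis is positive under plethysm and under restriction to reductive subgroups; the classical Cauchy identity is one such expansion. The common reason is complete reducibility.

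In the non-symmetric theory $G$ is replaced by $B$, and direct sums are replaced by filtrations. The ring $\bZ[P]$ has two distinguished bases. The Demazure characters $\kappa_\la$ (key polynomials in type $A$) are the characters of the Demazure modules $D_\la$. The Demazure atoms $a_\la$ are the characters of the van der Kallen modules $K_\la$. Each of the two families of modules is the set of standard objects of a highest weight structure \cite{vdK1} (see also \cite{SvdK}). Neither basis has nonnegative structure constants, and much work has gone into finding factors for which positivity survives.

Let us call a $B$-module $M$ a \emph{multiplier} if, for every $\mu\in P$, the module $M\T D_\mu$ is filtered by Demazure modules. One-dimensional modules of dominant weight are multipliers: this problem goes back to Joseph \cite{Jo} and was solved by Polo \cite{Po} and, in general, by Mathieu \cite{Ma}. It follows that $G$-modules are multipliers; for the corresponding rules in type $A$ see \cite{HLMW,AQ}. Feigin, Khoroshkin and Makedonskyi \cite{FKhM} made this filtration explicit for the symmetric powers of the vector representation. They used it to extend the non-symmetric Cauchy identity of Lascoux \cite{Las} to all staircase matrices (see also \cite{KhM,Pe}).

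Demazure modules themselves are usually not multipliers. Polo \cite[Question 2.9]{Po} and van der Kallen \cite[Section 6.3]{vdK2} asked whether $D_\la\T D_\mu$ has a filtration of a weaker kind, and Reiner and Shimozono conjectured that $\kappa_\la\kappa_\mu$ is a sum of atoms (see \cite{Pu}). Hodges \cite{Ho} has recently shown that even this conjecture is false. For crystals, the pairs whose tensor product is a union of Demazure crystals are described in \cite{Ko,ADG}. This leaves two basic questions.
\begin{itemize}
\item Which $B$-modules are multipliers?
\item Can the Weyl characters be completed to a basis of the whole ring $\bZ[P]$ with the same positivity properties?
\end{itemize}
For $G=\GL_n$ the Schubert polynomials give a partial answer to the second question. They are the characters of the Kra\'skiewicz--Pragacz modules \cite{KP}, and Watanabe \cite{Wa} proved that tensor products and Schur functors of these modules are again filtered by them. We are not aware of an analogue of this theory in the other Lie types.

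We show that both questions have the same answer. Let $\rho$ be the sum of the fundamental weights. We define the \emph{shifted van der Kallen modules} and the \emph{shifted atoms} by
\[
\tK_\la=\bC_\rho\T K_{\la-\rho},\qquad \ta_\la=\ch \tK_\la=e^\rho\, a_{\la-\rho},\qquad \la\in P .
\]
For dominant $\la$ the module $\tK_\la$ is the one-dimensional module $\bC_\la$. For antidominant $\la$ it is the irreducible $G$-module of lowest weight $\la$. Thus the two known families of multipliers occupy two opposite Weyl chambers, and the modules $\tK_\la$ fill in the remaining ones. Our first theorem is the classification.

\begin{theoremA}\label{thm:A} (Theorem \ref{thm:mult} and Corollary \ref{cor:multchar})
A finite-dimensional $B$-module is a multiplier if and only if it is filtered by shifted van der Kallen modules. For $f\in\bZ[P]$, all the products $f\kappa_\mu$ are sums of Demazure characters if and only if $f$ is a sum of shifted atoms.
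\end{theoremA}

The same class of modules is characterized by preserving van der Kallen filtrations. The main step in the proof is the following statement. It says that the highest weight structure with standard objects $\tK_\la$ is monoidal.

\begin{theoremA}\label{thm:B} (Theorem \ref{thm:tensor})
Tensor products and Schur functors of shifted van der Kallen modules are filtered by shifted van der Kallen modules.
\end{theoremA}

\begin{corA}\label{cor:C} (Corollary \ref{cor:LR})
The shifted atoms form a basis of $\bZ[P]$ which contains all Weyl characters and all dominant monomials, and
\[
\ta_\la\,\ta_\mu=\sum_{\nu\in P}N_{\la,\mu}^\nu\,\ta_\nu,\qquad
N_{\la,\mu}^\nu=\dim\Hom_B\bigl(\tK_\la\T \tK_\mu\T D_{\rho-\nu},\,\bC_\rho\bigr).
\]
\end{corA}

In terms of ordinary atoms, $e^\rho a_\la a_\mu$ is always a sum of atoms. The weight $\rho$ is the smallest one with this property (Corollary \ref{cor:sharp}).

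Our next theorem compares different groups. The analogous statement for Demazure modules already fails for the diagonal subgroup of $G\times G$.

\begin{theoremA}\label{thm:D} (Theorem \ref{thm:res})
Let $\varphi\colon H\to G$ be any homomorphism of reductive groups which maps a Borel subgroup $B_H$ into $B$. Then the restriction of $\tK_\la$ to $B_H$ is filtered by shifted van der Kallen modules of $H$.
\end{theoremA}

Finally, we come back to Cauchy identities. Staircase matrices form a Borel-stable subspace in a representation of a product of two general linear groups. We treat an arbitrary Borel-stable subspace.

\begin{theoremA}\label{thm:E} (Theorem \ref{thm:Cauchy})
Let $U$ be a $B$-stable subspace of a $G$-module, with weights $\mu_1,\dots,\mu_r$. Then $\det U\T S^N(U)$ is a multiplier for every $N\ge0$, and
\[
\prod_{j=1}^r\frac{e^{\mu_j}}{1-te^{\mu_j}}=\sum_{N\ge 0}\ \sum_{\la\in P}c_{N,\la}\,t^N\,\ta_\la,\qquad c_{N,\la}\in\bZ_{\ge0}.
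\]
\end{theoremA}

For triangular matrices the product of the numerators equals $e^\rho$, so one gets the atom positivity of the non-symmetric Cauchy kernel. For staircase tensors of order three the coefficients generalize the Kronecker coefficients, and the kernel without a monomial correction need not be a sum of atoms (Section \ref{ex:cube}). All our coefficients are dimensions of spaces of homomorphisms. We do not give combinatorial rules for them, so for matrices Theorem \ref{thm:E} does not replace the explicit formulas of \cite{FKhM}.

Here is the idea of the proofs. The dual of $D_\la$ is the space of sections of a line bundle on a Bott--Samelson variety $Z$. The dual of $\tK_\la$ is the space of sections of $\om_Z\T\cL$, where $\om_Z$ is the canonical bundle with its natural $B$-action and $\cL$ is pulled back from an ample bundle on $G/B$. Modules of the second kind make sense for any smooth projective $B$-variety with a generically finite equivariant map to the projectivization of a $G$-module. This larger class is visibly closed under tensor products and restrictions. We prove that each of its members is filtered by the modules $\tK_\la$. The tool is the Kawamata--Viehweg theorem, applied after a perturbation of the Bott--Samelson boundary; for this reason we work in characteristic zero. This way of using the vanishing theorem comes from the work of Brion \cite{Br} on positivity in the $K$-theory of flag varieties (see also \cite{AGM}). The passage from vanishing to filtrations is van der Kallen's \cite{vdK1}.

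The paper has four sections. In Section \ref{sec:geom} we realize the shifted modules geometrically. Section \ref{sec:van} contains the vanishing theorem and the resulting filtrations. Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:D} are proved in Section \ref{sec:tensor}, and Cauchy identities are the subject of Section \ref{sec:Cauchy}. Appendix \ref{sec:ex} collects examples.

\section{Geometry}\label{sec:geom}

The goal of this section is to write the modules $\tK_\la$ in terms of canonical bundles. The main definition is Definition \ref{def:pol} and the main result is Proposition \ref{prop:KisA}.

\subsection{Demazure and van der Kallen modules}

All reductive groups in this paper are connected, are defined over $\bC$ and have simply connected derived subgroup. (The last condition can always be achieved by passing to a finite cover.) We fix such a group $G$, a Borel subgroup $B$ and a maximal torus $T\subset B$. Let $P$ be the character lattice of $T$, with a $W$-invariant Euclidean norm. The roots of $B$ form the set $\Phi_+$ of positive roots. We write $\al_i$ for the simple roots, $s_i$ for the simple reflections and $w_0$ for the longest element of $W$. We fix $\rho\in P$ with $\langle\rho,\al_i^\vee\rangle=1$ for all $i$. It is unique up to a character of $G$, and $\rho-w_0\rho$ is the sum of the positive roots.

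All modules are rational and finite-dimensional. Let $\bC_\la$ be the one-dimensional $B$-module of weight $\la$. For dominant $\la$ let $V_\la$ be the irreducible $G$-module of highest weight $\la$.

For $\la\in P$ let $\la_+$ be the dominant weight in $W\la$ and let $w_\la$ be the shortest element with $\la=w_\la\la_+$. The Demazure module $D_\la\subset V_{\la_+}$ is the $B$-submodule generated by an extremal vector $v_\la$ of weight $\la$. For $\mu\in W\la$ we write $\mu\preceq\la$ if $D_\mu\subset D_\la$. This is equivalent to $w_\mu\le w_\la$ in the Bruhat order \cite{BGG}. The van der Kallen module is
\[
K_\la=D_\la\Big/\sum_{\mu\in W\la,\ \mu\prec\la}D_\mu .
\]
Both $D_\la$ and $K_\la$ are generated by their one-dimensional weight space of weight $\la$. The extremal weights of $V_{\la_+}$ have multiplicity one and are longer than the other weights. Hence for $\mu\ne\la$ we have
\begin{equation}\label{eq:weights}
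\begin{aligned}
\mu\text{ is a weight of }D_\la\ &\Longrightarrow\ |\mu|<|\la|\ \text{ or }\ \mu\prec\la,\\
\mu\text{ is a weight of }K_\la\ &\Longrightarrow\ |\mu|<|\la|.
\end{aligned}
\end{equation}
In particular, the characters $\kappa_\la=\ch D_\la$ form a basis of $\bZ[P]$, and so do the characters $a_\la=\ch K_\la$.

\begin{dfn}
The shifted van der Kallen module is $\tK_\la=\bC_\rho\T K_{\la-\rho}$. Its character is denoted by $\ta_\la$. A filtration of a $B$-module is called a \emph{Demazure}, a \emph{van der Kallen} or a \emph{shifted} filtration if all its subquotients are of the form $D_\la$, $K_\la$ or $\tK_\la$, respectively.
\end{dfn}

The module $\tK_\la$ is generated by a vector of weight $\la$ and does not depend on the choice of $\rho$.

\begin{rem}\label{rem:explicit}
The shifted modules are as explicit as the usual ones. By Joseph's presentation of $D_\la$ \cite{Jo}, the generator $v$ of $\tK_\la$ has defining relations
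\[
e_\al^{\max\{1,\,\langle\rho-\la,\al^\vee\rangle\}}\,v=0,\qquad \al\in\Phi_+,
\]
where $e_\al$ are the root vectors. If $\pi_if=(f-e^{-\al_i}s_if)/(1-e^{-\al_i})$ is the Demazure operator, then the standard recursion for atoms becomes
\[
\ta_{s_i\la+\al_i}=\pi_i\bigl(e^{-\al_i}\,\ta_\la\bigr)\qquad\text{for }\langle\la,\al_i^\vee\rangle\ge2 .
\]
These formulas are not used in the proofs.
\end{rem}

\subsection{Line bundles on the variety of galleries}

Let $\cL_\nu=G\times^B\bC_{-\nu}$ be the line bundle on $G/B$ attached to $\nu\in P$. Thus $H^0(G/B,\cL_\nu)=V_\nu^*$ for dominant $\nu$, and $\om_{G/B}=\cL_{w_0\rho-\rho}$. If we forget the action of $G$, then $\om_{G/B}\simeq\cL_{-2\rho}$.

Fix a reduced expression $w=s_{i_1}\cdots s_{i_\ell}$ and let $P_i$ be the minimal parabolic subgroups. The variety of galleries is
\[
\Gamma=\bigl\{(F_0,\dots,F_\ell)\in(G/B)^{\ell+1}:\ F_{j-1}\text{ and }F_j\text{ have the same image in }G/P_{i_j}\bigr\}.
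\]
Let $p_j\colon\Gamma\to G/B$ be the projections and put $\cL_j(\nu)=p_j^*\cL_\nu$. The map $p_0$ is an iterated $\bP^1$-bundle. The divisors $\pa_j=\{F_{j-1}=F_j\}$ are smooth, and their sum $\pa$ has simple normal crossings.

The fiber $Z$ of $p_0$ over the base point is the Bott--Samelson variety, and $\Gamma=G\times^BZ$. The restriction $\theta$ of $p_\ell$ to $Z$ is a birational morphism onto the Schubert variety $X_w=\overline{BwB/B}$. It maps $\pa Z=\pa\cap Z$ onto $\bigcup_{u<w}X_u$.

The formulas of the next lemma are well known (cf. \cite[Section 2.2]{BK}). We prove them because the equivariant structures matter.

\begin{lem}\label{lem:lines}
There are isomorphisms of $G$-equivariant line bundles on $\Gamma$ as follows.
\begin{enumerate}
\item $\cL_j(\nu)\simeq\cL_{j-1}(s_{i_j}\nu)\T\cO\bigl(\langle\nu,\al_{i_j}^\vee\rangle\,\pa_j\bigr)$.
\item The relative canonical bundle of $p_0$ is $\cO(-\pa)\T\cL_0(\rho)\T\cL_\ell(-\rho)$.
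\item $\cL_0(\rho)\T\cL_\ell(-w^{-1}\rho)\simeq\cO(E)$ for a divisor $E=\sum_jm_j\pa_j$ with all $m_j>0$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1) everything is pulled back from the variety of pairs $(F_{j-1},F_j)$, so we may assume that $\ell=j=1$. Put $\al=\al_{i_1}$ and $k=\langle\nu,\al^\vee\rangle$. The bundle $\cL_1(\nu)\T\cO(-k\pa_1)$ has degree zero on the fibers of $p_0$. Hence it is the pull-back of its restriction to the section $\pa_1\simeq G/B$. The normal bundle of $\pa_1$ is the relative tangent bundle $\cL_\al$ of $G/B\to G/P_{i_1}$. So the restriction is $\cL_{\nu-k\al}=\cL_{s_{i_1}\nu}$.

The relative canonical bundle of $p_0$ is $\bigotimes_j\cL_j(-\al_{i_j})$. Part (1) with $\nu=\rho-\al_{i_j}$ gives
\[
\cL_j(-\al_{i_j})\simeq\cO(-\pa_j)\T\cL_{j-1}(\rho)\T\cL_j(-\rho),
\]
and the product over $j$ is (2).

For (3) put $\rho_j=s_{i_j}\cdots s_{i_1}\rho$ and
\[
m_j=\langle\rho_{j-1},\al_{i_j}^\vee\rangle=\langle\rho,\,s_{i_1}\cdots s_{i_{j-1}}\al_{i_j}^\vee\rangle .
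\]
These numbers are positive because the expression is reduced. Part (1) with $\nu=\rho_j$ gives $\cO(m_j\pa_j)\simeq\cL_{j-1}(\rho_{j-1})\T\cL_j(-\rho_j)$. It remains to multiply over $j$.
\end{proof}

We use the following standard theorem; see \cite[Chapter 3]{BK}.

\begin{thm}\label{thm:Dem}
Let $\nu$ be dominant. The restriction map $H^0(G/B,\cL_\nu)\to H^0(X_w,\cL_\nu)$ is dual to the inclusion $D_{w\nu}\subset V_\nu$. Moreover, $H^0(Z,\theta^*\cL_\nu)=H^0(X_w,\cL_\nu)$ and $H^i(Z,\theta^*\cL_\nu)=0$ for $i>0$.
\end{thm}

\subsection{Polarized $B$-varieties}

We write $\bP(V)$ for the space of lines in $V$.

\begin{dfn}\label{def:pol}
A \emph{polarized $B$-variety} is a smooth irreducible projective $B$-variety $Y$, together with a $G$-module $V$ and a $B$-equivariant morphism $f\colon Y\to\bP(V)$ which is generically finite onto its image. To it we attach the $B$-module
\[
\sA(Y)=H^0\bigl(Y,\ \om_Y\T f^*\cO(1)\bigr)^* .
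\]
\end{dfn}

It is essential here that $V$ is a module over $G$, and not only over $B$.

\begin{lem}\label{lem:prod}
If $Y$ and $Y'$ are polarized $B$-varieties, then $Y\times Y'$ has a polarization for which $\sA(Y\times Y')\simeq\sA(Y)\T\sA(Y')$.
\end{lem}

\begin{proof}
Use the Segre embedding $\bP(V)\times\bP(V')\to\bP(V\T V')$, the equality $\om_{Y\times Y'}=\om_Y\boxtimes\om_{Y'}$ and the K\"unneth formula.
\end{proof}

\begin{prop}\label{prop:KisA}
Let $\mu\in P$ and let $Z$ be a Bott--Samelson variety of $w_\mu$, polarized by the map $Z\to G/B\hookrightarrow\bP(V_{\mu_++\rho})$. Then $\sA(Z)\simeq\bC_\rho\T K_\mu=\tK_{\mu+\rho}$.
\end{prop}

\begin{proof}
The pull-back of $\cO(1)$ is $\theta^*\cL_{\mu_++\rho}$. The restriction of $\cL_0(\rho)$ to $Z$ is the trivial bundle with fiber $\bC_{-\rho}$. By Lemma \ref{lem:lines}(2),
\[
\sA(Z)^*=\bC_{-\rho}\T H^0\bigl(Z,\ \theta^*\cL_{\mu_+}(-\pa Z)\bigr).
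\]
The divisor $\pa Z$ is reduced. So, by Theorem \ref{thm:Dem}, the second factor consists of the sections of $\cL_{\mu_+}$ on $X_{w_\mu}$ which vanish on all $X_u$ with $u<w_\mu$. These are the linear forms on $D_\mu$ which vanish on all $D_{u\mu_+}$ with $u<w_\mu$. Since $w_\mu$ is the shortest element of its coset, the weights $u\mu_+$ run exactly over the weights $\nu\prec\mu$. Hence the second factor is $K_\mu^*$.
\end{proof}

\begin{example}\label{ex:V}
For dominant $\la$ one has $\tK_{w_0\la}\simeq V_\la$. Indeed, for $\mu=w_0\la-\rho$ we have $w_\mu=w_0$ and $\mu_+=\la-w_0\rho$. The map $\theta$ is birational onto the smooth variety $G/B$, so $\theta_*\om_Z=\om_{G/B}$ and
\[
\tK_{w_0\la}^*=H^0\bigl(G/B,\ \om_{G/B}\T\cL_{\la-w_0\rho+\rho}\bigr)=H^0(G/B,\cL_\la).
\]
In particular, $\tK_0$ is the trivial module, that is, $K_{-\rho}=\bC_{-\rho}$.
\end{example}

\section{Vanishing theorem and standard filtrations}\label{sec:van}

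In this section we prove that $\sA(Y)$ has a shifted filtration for every polarized $B$-variety $Y$ (Theorem \ref{thm:A(Y)}).

\subsection{The vanishing theorem}

We call a $B$-module $M$ \emph{acyclic} if $\Ext^i_B(M,\bC)=H^i(B,M^*)$ vanishes for all $i>0$. An extension of acyclic modules is acyclic. Since $G$-modules are completely reducible, for every $B$-module $N$ one has
\begin{equation}\label{eq:BG}
H^i(B,N)=H^i(G/B,\ G\times^BN)^G
\end{equation}
(see \cite[I.4.5 and I.5.12]{Ja}). We need the Kawamata--Viehweg theorem in the following form \cite[Theorem 9.1.18]{Laz}.

\begin{thm}\label{thm:KV}
Let $X$ be a smooth complex projective variety and let $\cL$ be a line bundle on $X$. Suppose that $\cL$ is numerically equivalent to a sum $\Delta+\Theta$ of $\bQ$-divisors, where $\Theta$ is nef and big, and $\Delta$ has simple normal crossing support and coefficients in $[0,1)$. Then $H^i(X,\om_X\T\cL)=0$ for $i>0$.
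\end{thm}

Recall that if a morphism is generically finite onto its image, then the pull-back of an ample class is nef and big.

\begin{thm}\label{thm:van}
For every polarized $B$-variety $Y$ and every $\mu\in P$, the module $\sA(Y)\T\bC_{-\rho}\T D_\mu$ is acyclic.
\end{thm}

\begin{proof}
Put $N=\sA(Y)^*\T\bC_\rho\T D_\mu^*$. Let $\Gamma$ and $Z$ correspond to a reduced expression of $w=w_\mu$, and let
\[
\cX=G\times^B(Y\times Z).
\]
This variety is smooth. It is projective, because a power of an ample line bundle on $Y\times Z$ admits a $B$-linearization. The projection $\cX\to\Gamma$ is a fiber bundle with fiber $Y$. We keep the notation $p_j$, $\cL_j(\nu)$, $\pa$ and $E$ for the pull-backs to $\cX$; the divisor $\pa$ still has simple normal crossings. Consider the $G$-equivariant morphism
\[
\Psi\colon\cX\to G/B\times\bP(V)\times G/B,\qquad [g,y,z]\mapsto\bigl(gB,\ gf(y),\ g\theta(z)\bigr).
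\]
Its first and last components are $p_0$ and $p_\ell$. On the fiber $Y\times Z$ of $p_0$ it is $f\times\theta$, so $\Psi$ is generically finite onto its image. Let $\cM$ be the pull-back of $\cO(1)$ from the middle factor, and put
\[
\cF=\om_{\cX/\Gamma}\T\cM\T\cL_0(-\rho)\T\cL_\ell(\mu_+).
\]

We first relate $\cF$ to $N$. The restriction of $\cF$ to $Y\times Z$ is the $B$-equivariant bundle
\[
\bC_\rho\T\bigl((\om_Y\T f^*\cO(1))\boxtimes\theta^*\cL_{\mu_+}\bigr).
\]
By Theorem \ref{thm:KV} for $Y$, Theorem \ref{thm:Dem} for $Z$ and the K\"unneth formula, its space of sections is $N$ and its higher cohomology vanishes. Hence $Rp_{0*}\cF=G\times^BN$, and \eqref{eq:BG} gives
\[
H^i(B,N)=H^i(\cX,\cF)^G .
\]

It remains to show that $H^i(\cX,\cF)=0$ for $i>0$. From now on we forget the action of $G$. By Lemma \ref{lem:lines}(2) and the isomorphism $\om_{G/B}\simeq\cL_{-2\rho}$,
\[
\om_\cX\simeq\om_{\cX/\Gamma}\T\cO(-\pa)\T\cL_0(-\rho)\T\cL_\ell(-\rho).
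\]
Therefore
\[
\cF\simeq\om_\cX\T\cO(\pa)\T\cM\T\cL_\ell(\mu_++\rho).
\]
Let $\ve>0$ be rational. By Lemma \ref{lem:lines}(3), in additive notation, the class of $\cF\T\om_\cX^{-1}$ is $\Delta+\Theta$, where
\[
\Delta=\pa-\ve E,\qquad \Theta=\cL_0(\ve\rho)+\cM+\cL_\ell\bigl(\mu_++\rho-\ve w^{-1}\rho\bigr).
\]
Take $\ve$ small. Then the coefficients $1-\ve m_j$ of $\Delta$ lie in $(0,1)$, because all $m_j$ are positive. The rational weights $\ve\rho$ and $\mu_++\rho-\ve w^{-1}\rho$ are strictly dominant. So $\Theta$ is the pull-back under $\Psi$ of an ample class, and it is nef and big. Theorem \ref{thm:KV} completes the proof.
\end{proof}

\subsection{Cohomological criteria}

The next two statements are due to van der Kallen \cite{vdK1,vdK2}. In characteristic zero they follow quickly from Theorem \ref{thm:van}, so we include the proofs.

\begin{cor}\label{cor:orth}
All modules $K_\la\T D_\mu$ are acyclic, and $\dim\Hom_B(K_\la\T D_\mu,\bC)=\delta_{\la,-\mu}$.
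\end{cor}

\begin{proof}
Acyclicity follows from Theorem \ref{thm:van} and Proposition \ref{prop:KisA}. The space of homomorphisms equals $\Hom_B(D_\mu,K_\la^*)$ and also $\Hom_B(K_\la,D_\mu^*)$. If it is nonzero, then $-\mu$ is a weight of $K_\la$ and $-\la$ is a weight of $D_\mu$. By \eqref{eq:weights} this forces $|\la|=|\mu|$ and then $\mu=-\la$. For $\mu=-\la$ the space is spanned by the composition $D_{-\la}\to\bC_{-\la}\to K_\la^*$, since the weight $-\la$ has multiplicity one in $K_\la^*$.
\end{proof}

\begin{prop}\label{prop:crit}
Let $M$ be a $B$-module.
\begin{enumerate}
\item $M$ has a Demazure filtration if and only if $M\T K_\mu$ is acyclic for all $\mu$. In this case $D_\la$ occurs $\dim\Hom_B(M\T K_{-\la},\bC)$ times.
\item $M$ has a van der Kallen filtration if and only if $M\T D_\mu$ is acyclic for all $\mu$. In this case $K_\la$ occurs $\dim\Hom_B(M\T D_{-\la},\bC)$ times.
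\end{enumerate}
In particular, the existence of a Demazure, van der Kallen or shifted filtration is inherited by direct summands.
\end{prop}

\begin{proof}
The ``only if'' parts and the multiplicities follow from Corollary \ref{cor:orth}. We prove the two converses together.

In case (1) put $\Delta_\la=D_\la$ and $\nabla_\la=K_{-\la}^*$, and write $\mu<\la$ if $|\mu|<|\la|$ or $\mu\prec\la$. In case (2) put $\Delta_\la=K_\la$ and $\nabla_\la=D_{-\la}^*$, and write $\mu<\la$ if $|\mu|<|\la|$ or $-\mu\prec-\la$. By \eqref{eq:weights}, the kernel of $\Delta_\la\twoheadrightarrow\bC_\la$ and the cokernel of $\bC_\la\hookrightarrow\nabla_\la$ have only weights $\mu<\la$.

Suppose that $M\ne0$ and $\Ext^i_B(M,\nabla_\mu)=0$ for all $\mu$ and all $i>0$. Choose a minimal $\la$ with $\Hom_B(M,\bC_\la)\ne0$. For $\mu<\la$ we have $\Hom_B(M,\nabla_\mu/\bC_\mu)=0$, so $\Ext^1_B(M,\bC_\mu)$ embeds into $\Ext^1_B(M,\nabla_\mu)=0$. Hence a nonzero map $M\to\bC_\la$ lifts to a map $M\to\Delta_\la$. The lift is surjective, since its image contains the generator. By Corollary \ref{cor:orth} and the long exact sequence, its kernel satisfies the same hypothesis as $M$. We conclude by induction on $\dim M$.
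\end{proof}

Let us record the counterpart for characters (cf. \cite{FL}). For $f,g\in\bZ[P]$ put
\[
(f,g)=\CT\Bigl(fg\prod_{\al\in\Phi_+}(1-e^\al)\Bigr),
\]
where $\CT$ is the constant term. If $\mathfrak n$ is the Lie algebra of the unipotent radical of $B$, then $H^i(B,N)=H^i(\mathfrak n,N)^T$. The Chevalley--Eilenberg complex therefore shows that $(\ch M,\ch M')$ is the Euler characteristic of $\Ext^\bullet_B(M\T M',\bC)$. By Corollary \ref{cor:orth},
\begin{equation}\label{eq:pairing}
(a_\la,\kappa_\mu)=\delta_{\la,-\mu}.
\end{equation}

\subsection{Shifted filtrations}

Applying Proposition \ref{prop:crit}(2) to $M\T\bC_{-\rho}$, we see that $M$ has a shifted filtration if and only if all modules $M\T\bC_{-\rho}\T D_\mu$ are acyclic. In this case the multiplicities are
\begin{equation}\label{eq:mult}
[M:\tK_\la]=\dim\Hom_B(M\T D_{\rho-\la},\,\bC_\rho).
\end{equation}
Thus Theorem \ref{thm:van} takes the following form.

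\begin{thm}\label{thm:A(Y)}
For every polarized $B$-variety $Y$ the module $\sA(Y)$ has a shifted filtration.
\end{thm}

\begin{example}\label{ex:dom}
Let $\la$ be dominant and let $Y$ be the point $[v_\la]\in\bP(V_\la)$. Then $\sA(Y)=\bC_\la$. A shifted filtration of a one-dimensional module has a single step, so $\tK_\la=\bC_\la$.
\end{example}

\section{Tensor products and restrictions}\label{sec:tensor}

We now prove the main theorems. The first and the last of them follow from Theorem \ref{thm:A(Y)} by an operation on polarized varieties.

\subsection{The monoidal structure}

\begin{thm}\label{thm:tensor}
If $M$ and $M'$ have shifted filtrations, then so do $M\T M'$ and all Schur functors of $M$.
\end{thm}

\begin{proof}
The module $M\T M'$ is filtered by products $\tK_\la\T\tK_\mu$. By Proposition \ref{prop:KisA} and Lemma \ref{lem:prod}, such a product is $\sA(Z\times Z')$ for two Bott--Samelson varieties $Z$ and $Z'$. It has a shifted filtration by Theorem \ref{thm:A(Y)}. A Schur functor of $M$ is a direct summand of a tensor power of $M$, so the last assertion of Proposition \ref{prop:crit} applies.
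\end{proof}

\begin{cor}\label{cor:LR}
The shifted atoms form a basis of $\bZ[P]$. For dominant $\la$ one has $\ta_\la=e^\la$ and $\ta_{w_0\la}=\chi_\la$. The structure constants of this basis are
\[
N_{\la,\mu}^\nu=\dim\Hom_B\bigl(\tK_\la\T \tK_\mu\T D_{\rho-\nu},\,\bC_\rho\bigr).
\]
Every Schur function, evaluated at the monomials of $\ta_\la$, is a sum of shifted atoms.
\end{cor}

\begin{proof}
Multiplication by $e^\rho$ takes a basis to a basis. The remaining statements follow from Examples \ref{ex:V} and \ref{ex:dom}, Theorem \ref{thm:tensor} and formula \eqref{eq:mult}.
\end{proof}

In particular, $N_{w_0\la,w_0\mu}^{w_0\nu}=c_{\la,\mu}^\nu$ for dominant $\la$, $\mu$ and $\nu$.

\subsection{Classification of multipliers}

\begin{thm}\label{thm:mult}
The following properties of a $B$-module $M$ are equivalent:
\begin{enumerate}
\item $M\T D_\mu$ has a Demazure filtration for every $\mu\in P$;
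\item $M\T K_\nu$ has a van der Kallen filtration for every $\nu\in P$;
\item $M$ has a shifted filtration.
\end{enumerate}
\end{thm}

\begin{proof}
By Proposition \ref{prop:crit}, each of (1) and (2) says that $M\T D_\mu\T K_\nu$ is acyclic for all $\mu$ and $\nu$. So they are equivalent.

Assume (2) and take $\nu=-\rho$. By Example \ref{ex:V}, the module $M\T\bC_{-\rho}=M\T K_{-\rho}$ has a van der Kallen filtration. This is (3).

Assume (3). By Theorem \ref{thm:tensor}, the module $M\T\tK_{\nu+\rho}=\bC_\rho\T M\T K_\nu$ has a shifted filtration. This is (2).
\end{proof}

\begin{cor}\label{cor:multchar}
For all $\la,\mu\in P$ one has
\begin{equation}\label{eq:keyLR}
\ta_\la\,\kappa_\mu=\sum_{\nu\in P}N_{\la,\,\rho-\nu}^{\rho-\mu}\;\kappa_\nu .
\end{equation}
For any $f\in\bZ[P]$, the coefficient of $\ta_\la$ in $f$ equals the coefficient of $\kappa_\rho$ in $f\kappa_{\rho-\la}$. Consequently, all products $f\kappa_\mu$ are sums of Demazure characters if and only if $f$ is a sum of shifted atoms.
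\end{cor}

\begin{proof}
By \eqref{eq:pairing}, the coefficient of $\kappa_\nu$ in an element $g$ is $(g,a_{-\nu})$, and the coefficient of $\ta_\nu$ in $g$ is $(e^{-\rho}g,\kappa_{\rho-\nu})$. The pairing depends only on the product of its arguments. Hence
\[
(\ta_\la\kappa_\mu,\,a_{-\nu})=(e^{-\rho}\,\ta_\la\,\ta_{\rho-\nu},\,\kappa_\mu)=N_{\la,\,\rho-\nu}^{\rho-\mu},
\]
which is \eqref{eq:keyLR}. Since $a_{-\rho}=e^{-\rho}$, we also have $(e^{-\rho}f,\kappa_{\rho-\la})=(f\kappa_{\rho-\la},a_{-\rho})$. This is the second statement, and it gives the ``only if'' part of the third. The ``if'' part follows from \eqref{eq:keyLR} and Corollary \ref{cor:LR}.
\end{proof}

Thus a single family of nonnegative integers describes the products of shifted atoms with shifted atoms, with atoms and with Demazure characters. We note two more consequences.

\begin{cor}
The Demazure module $D_\la$ is a quotient of $\tK_\la$. It is a multiplier if and only if $D_\la\simeq\tK_\la$.
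\end{cor}

\begin{proof}
The module $\tK_\la=\tK_\la\T D_0$ has a Demazure filtration. Its only simple quotient is $\bC_\la$, so the top subquotient of the filtration is $D_\la$. If $D_\la$ is a multiplier, the same argument for a shifted filtration of $D_\la$ gives a surjection $D_\la\to\tK_\la$, so the two modules are isomorphic. The converse is contained in Theorem \ref{thm:mult}.
\end{proof}

\begin{cor}\label{cor:sharp}
Let $\eta\in P$. All products $e^\eta a_\la a_\mu$ are sums of atoms if and only if $\eta-\rho$ is dominant.
\end{cor}

\begin{proof}
The condition means that all products $e^{\eta-\rho}\,\ta_\la\,\ta_\mu$ are sums of shifted atoms. If $\eta-\rho$ is dominant, then $e^{\eta-\rho}=\ta_{\eta-\rho}$ and Corollary \ref{cor:LR} applies. Conversely, take $\la=\mu=0$. Then $e^{\eta-\rho}$ is a sum of shifted atoms, and hence a sum of Demazure characters by \eqref{eq:keyLR}. Every Demazure character contains a dominant monomial, so $\eta-\rho$ is dominant.
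\end{proof}

\subsection{Restriction along a homomorphism}

\begin{thm}\label{thm:res}
Let $H$ be a reductive group with a Borel subgroup $B_H$, and let $\varphi\colon H\to G$ be a homomorphism with $\varphi(B_H)\subset B$. If a $B$-module has a shifted filtration, then its restriction to $B_H$ has a shifted filtration with respect to $H$. Equivalently, the restriction of a multiplier is a multiplier.
\end{thm}

\begin{proof}
It suffices to treat $\tK_\la$. By Proposition \ref{prop:KisA} we have $\tK_\la=\sA(Z)$ for a polarized $B$-variety $f\colon Z\to\bP(V)$. Through $\varphi$ the group $B_H$ acts on $Z$ and the whole group $H$ acts on $V$. So $f$ is also a polarized $B_H$-variety, and the $B_H$-module attached to it is the restriction of $\tK_\la$. Now apply Theorem \ref{thm:A(Y)} to $H$.
\end{proof}

If $\varphi$ also maps the chosen maximal torus of $H$ into $T$, it follows that the induced homomorphism of character rings takes shifted atoms to sums of shifted atoms. For antidominant weights this is the usual branching of irreducible representations.

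\section{Borel-stable subspaces and Cauchy identities}\label{sec:Cauchy}

In this section we apply Theorem \ref{thm:A(Y)} to projective spaces.

\subsection{The symmetric algebra of a $B$-stable subspace}

\begin{thm}\label{thm:Cauchy}
Let $V$ be a $G$-module and let $U\subset V$ be a $B$-stable subspace with weights $\mu_1,\dots,\mu_r$. Then $\det U\T S^N(U)$ has a shifted filtration for every $N\ge0$, and so it is a multiplier. One has
\[
\prod_{j=1}^r\frac{e^{\mu_j}}{1-te^{\mu_j}}=\sum_{N,\la}c_{N,\la}\,t^N\,\ta_\la,\qquad
c_{N,\la}=\dim\Hom_B\bigl(\det U\T S^N(U)\T D_{\rho-\la},\,\bC_\rho\bigr).
\]
\end{thm}

\begin{proof}
We may assume that $r\ge1$. Polarize $Y=\bP(U)$ by the Veronese embedding $\bP(U)\subset\bP(V)\to\bP(S^{N+r}V)$. The Euler sequence gives an equivariant isomorphism $\om_Y\simeq\det U^*\T\cO(-r)$. Hence
\[
\sA(Y)=H^0\bigl(Y,\ \det U^*\T\cO(N)\bigr)^*\simeq\det U\T S^N(U).
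\]
It remains to apply Theorems \ref{thm:A(Y)} and \ref{thm:mult} and formula \eqref{eq:mult}.
\end{proof}

The factor $\det U$ plays the same role here as in the vanishing theorem of Griffiths \cite{Gr}.

\begin{example}
Let $G=\GL_n$ and let $U$ be spanned by the first $k$ basis vectors of $\bC^n$. Write $h_N$ for the complete symmetric polynomial. We obtain that
\[
x_1\cdots x_k\;h_N(x_1,\dots,x_k)\;\kappa_\mu(x_1,\dots,x_n)
\]
is a sum of key polynomials for all $\mu$, and that this expansion comes from a filtration. For $k=n$ this is the Pieri filtration described in \cite{FKhM}. For $k<n$ the expansion without the factor $x_1\cdots x_k$ has signs in general \cite{AQ}.
\end{example}

\subsection{Staircase tensors}

Let $G=\GL_{n_1}\times\dots\times\GL_{n_d}$ and let $B$ be the product of the upper triangular subgroups. A \emph{staircase} is a subset
\[
\bbY\subset[1,n_1]\times\dots\times[1,n_d]
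\]
of integer points which is closed under decreasing any coordinate. The basis tensors labeled by $\bbY$ span a $B$-stable subspace of $\bC^{n_1}\T\dots\T\bC^{n_d}$. For $d=2$ these are the staircase matrices of \cite{FKhM}, with the order of the columns reversed. Let $r_{k,i}$ be the number of points of $\bbY$ whose $k$-th coordinate equals $i$, and let $x^{(k)}=(x^{(k)}_1,\dots,x^{(k)}_{n_k})$.

\begin{cor}\label{cor:tensors}
For every staircase $\bbY$ there are nonnegative integers $c_{\la^1,\dots,\la^d}$, where $\la^k\in\bZ^{n_k}$, such that
\[
\prod_{k,i}\bigl(x^{(k)}_i\bigr)^{r_{k,i}-(n_k+1-i)}
\prod_{(i_1,\dots,i_d)\in\bbY}\frac{1}{1-x^{(1)}_{i_1}\cdots x^{(d)}_{i_d}}
=\sum_{\la^1,\dots,\la^d}c_{\la^1,\dots,\la^d}\prod_{k=1}^d a_{\la^k}\bigl(x^{(k)}\bigr).
\]
\end{cor}

\begin{proof}
Choose $\rho=(n_k,n_k-1,\dots,1)$ on the $k$-th factor. Set $t=1$ in Theorem \ref{thm:Cauchy}, which is harmless because $N$ is determined by the degree, and divide by $e^\rho$. Atoms of a product of groups are products of atoms.
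\end{proof}

If $d=3$ and $\bbY$ is the whole box, then $\det U\T S^N(U)$ is a $G$-module. By Example \ref{ex:V}, the nonzero coefficients are in this case the Kronecker coefficients.

\appendix
\section{Examples}\label{sec:ex}

\subsection{The group $\SL_2$}

We identify $P$ with $\bZ$ and write $e^n=q^n$. For $n\ge0$ the shifted atoms are
\[
\ta_n=q^n,\qquad \ta_{-n}=q^{-n}+q^{-n+2}+\dots+q^n .
\]
A Laurent polynomial $\sum_kb_kq^k$ with nonnegative integer coefficients is a sum of shifted atoms if and only if
\[
b_{-k-2}\le b_{-k}\le b_k\qquad\text{for all }k\ge0 .
\]
By Theorem \ref{thm:res}, these inequalities hold for the restriction of any shifted atom of any group $G$ along any homomorphism $\SL_2\to G$ compatible with the Borel subgroups and the tori.

\subsection{The group $\GL_3$}

We take $\rho=(2,1,0)$. Remark \ref{rem:explicit} gives
\begin{gather*}
\ta_{(1,0,0)}=x_1,\qquad \ta_{(0,1,0)}=x_1+x_2+\frac{x_1x_2}{x_3},\qquad \ta_{(0,0,1)}=x_1+x_2+x_3,\\
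\ta_{(1,2,-1)}=\frac{x_1x_2(x_1+x_2)}{x_3},\qquad
\ta_{(0,2,0)}=x_1^2+x_1x_2+x_2^2+\frac{x_1x_2(x_1+x_2)}{x_3}.
\end{gather*}
So the shifted atoms differ from the Schubert polynomials. An instance of Corollary \ref{cor:LR} is
\[
\ta_{(0,1,0)}^{\,2}=\bigl(\ta_{(0,2,0)}+\ta_{(2,2,-2)}\bigr)+\bigl(\ta_{(1,1,0)}+\ta_{(1,2,-1)}\bigr).
\]
The two brackets are the characters of the symmetric and the exterior square of $\tK_{(0,1,0)}$.

The key polynomial $x_1+x_2$ equals $\ta_{(0,1,0)}-\ta_{(1,1,-1)}$, so $D_{(0,1,0)}$ is not a multiplier. Corollary \ref{cor:multchar} locates the failure. Since $\rho-(1,1,-1)=(1,0,1)$, the product with $\kappa_{(1,0,1)}$ must contain $\kappa_\rho$ with coefficient $-1$. Indeed,
\[
(x_1+x_2)\,\kappa_{(1,0,1)}=\kappa_{(2,0,1)}+\kappa_{(1,2,0)}+\kappa_{(1,1,1)}-\kappa_{(2,1,0)} .
\]

\subsection{Triangular matrices}

Let $d=2$, $n_1=n_2=n$ and $\bbY=\{(i,j):i+j\le n+1\}$. Then $r_{k,i}=n+1-i$, so the monomial in Corollary \ref{cor:tensors} equals $1$. We find that
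\[
\prod_{i+j\le n+1}\frac1{1-x_iy_j}
\]
is a sum of products $a_\la(x)a_\mu(y)$. This agrees with the identity of Lascoux \cite{Las}, once the key polynomials in it are expanded into atoms.

\subsection{A staircase tensor of order three}\label{ex:cube}

For $d=2$ the Cauchy kernel of any staircase is a sum of products of atoms, with no monomial factor \cite{FKhM}. We show that this fails for $d=3$. Let $\bbY$ be the cube $[1,3]^3$ without the three points $(3,3,k)$. We claim that $a_{(1,1,1)}(x)\,a_{(1,1,1)}(y)\,a_{(1,1,1)}(z)$ occurs in
\[
\prod_{(i,j,k)\in\bbY}\frac1{1-x_iy_jz_k}
\]
with coefficient $-1$.

By \eqref{eq:pairing}, the coefficient of $a_{(1,1,1)}$ in a cubic form $g(x_1,x_2,x_3)$ is
\[
\psi(g)=[x_1x_2x_3]g-[x_2^2x_3]g-[x_1x_3^2]g+[x_3^3]g,
\]
where the brackets denote coefficients of monomials. Let $s_\nu$ be a Schur polynomial with $|\nu|+j=3$. A direct check shows that $\psi(s_\nu x_3^j)$ equals $1$ if $\nu=(1,1,1)$ or $j=3$, and equals $0$ otherwise.

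By the classical Cauchy identity, applying $\psi$ in the variables $z$ leaves the third elementary symmetric function of the eight products $x_iy_j$ with $(i,j)\ne(3,3)$. By the dual Cauchy identity, this function is
\[
\sum_{j=0}^3(-1)^j(x_3y_3)^j\sum_{|\nu|=3-j}s_\nu(x)\,s_{\nu'}(y),
\]
where $\nu'$ is the transposed partition. Now apply $\psi$ in $x$ and in $y$. The partitions $\nu$ and $\nu'$ cannot both be $(1,1,1)$, so only the term $j=3$ survives. It gives $-1$.

\end{document}
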